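# Character degrees of general linear groups over finite local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Onn conjectured that the character degrees of $GL_n(\mathfrak o/\mathfrak p^\ell)$ and their multiplicities are polynomials in the size $q$ of the residue field. We disprove this for every $\ell\ge2$. Whether a given degree occurs at all can depend on whether an arbitrarily prescribed irreducible integer polynomial has a zero in $\mathbb F_q$, and the same is true for $GL_n(\mathbb Z_p)$. For $\ell=3$, the number of points of any affine variety is a linear combination of multiplicities. The proof compares characters with matrices over a dual bimodule and recovers a quadratic form from a single degree.

Let $q$ be a power of a prime $p$. Let $\mathfrak o$ be either $\mathbb F_q[[t]]$ or the ring of Witt vectors of $\mathbb F_q$ (for $q=p$, this is $\mathbb Z_p$), with maximal ideal $\mathfrak p$. We put $\mathfrak o_\ell=\mathfrak o/\mathfrak p^\ell$ and $\mathfrak o_\infty=\mathfrak o$. All characters are complex and continuous.

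By the work of Green [Gr], for each $n$ there are finitely many polynomials $D_i,m_i\in\mathbb Q[T]$ such that the irreducible characters of $GL_n(\mathbb F_q)$ satisfy
$$\sum_\chi\chi(1)^{-s}=\sum_i m_i(q)\,D_i(q)^{-s}.$$
Onn [O] conjectured that such a formula exists for the automorphism groups of the finite $\mathfrak o$-modules of any fixed type, in particular for $GL_n(\mathfrak o_\ell)$. It would follow that, for every polynomial $D$, the number of irreducible characters of degree $D(q)$ is a polynomial in $q$ for large $q$.

**Theorem 1.** *Let $P\in\mathbb Z[T]$ be irreducible of positive degree, and let $2\le\ell\le\infty$. There are a number $n$ and a polynomial $D\in\mathbb Z[T]$ such that, for all sufficiently large $p$, the group $GL_n(\mathfrak o_\ell)$ has an irreducible character of degree $D(q)$ if and only if $P$ has a zero in $\mathbb F_q$.*

The case $P=T^2+1$ shows that the conjecture is false for every $\ell\ge2$. Congruence conditions do not repair it. A function of $p$ is called *PORC* if, for some modulus, it agrees on each residue class with a polynomial, up to finitely many exceptions.

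**Corollary.** *For each finite $\ell\ge2$ there are $n$ and $D$ such that the number of irreducible characters of $GL_n(\mathbb Z/p^\ell)$ of degree $D(p)$ is not PORC. There are also such $n$ and $D$ for $SL_n(\mathbb Z_p)$.*

Our second result concerns the multiplicities themselves.

**Theorem 2.** *Let $Y$ be an affine scheme of finite type over $\mathbb Z$. There are finitely many numbers $n_i$, polynomials $D_i\in\mathbb Z[T]$ and rational functions $c_i\in\mathbb Q(T)$ such that, for all sufficiently large $p$,*
$$|Y(\mathbb F_q)|=\sum_i c_i(q)\cdot\#\{\chi\in\operatorname{Irr}GL_{n_i}(\mathfrak o_3)\mid\chi(1)=D_i(q)\}.$$

**Remarks.**

**1. Earlier work.** Polynomial formulas were found by Onn [O] for $n=2$, by Avni, Klopsch, Onn and Voll [AKOV] for $n=3$ and large $p$, and by Singla [S] for $\ell=2$ and $n\le4$. Jackson [J] showed that for large $p$ all degrees are values of finitely many polynomials. Theorem 1 concerns which of these values occur.

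We use the following theorem of Hadas [Ha], which for $\ell=2$ is due to Singla [S]: *for fixed $n$ and finite $\ell$, and for large $p$, the two choices of $\mathfrak o$ give groups $GL_n(\mathfrak o_\ell)$ with the same degrees and multiplicities.* Thus we can work with $\mathbb F_q[t]/(t^\ell)$.

Non-polynomial behaviour was known for unipotent groups built for the purpose, see Halasi and Pálfy [HP]. Here the group is prescribed, and all the information has to be placed in $n$ and $D$. Theorem 2 is modelled on the universality theorem of Belkale and Brosnan [BB] for graph hypersurfaces.

**2. About the proof.** Our use of duality resembles an idea of Ringel [R]. To compare the modules over a hereditary algebra with those over a cluster-concealed algebra, he regards both as matrices over bimodules. One bimodule consists of extensions and the other of homomorphisms. They are dual, so that one quadratic form governs both problems.

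Such a duality enters here three times. Characters are compared with matrices over the dual of an algebra, and the power of $q$ in a degree becomes the value of a quadratic form (section 3). The duality of Hom and Ext shows that the underlying bilinear form is symmetric (section 1). For $\ell=2$, we exchange an extension problem for a homomorphism problem (section 7).

In [R] the form is known and the objects are obtained from its roots. We go the other way: one value of the form, at a sufficiently general vector, determines all its coefficients (section 5). The coefficients can be made to record the incidences of any configuration of points and lines (section 6).

**3. Scope.** The numbers $n$ we obtain are very large, and we do not determine the smallest counterexample. We do not decide whether the total number of irreducible characters is a polynomial, nor Onn's further conjecture that the degrees are independent of the choice of $\mathfrak o$ for all $p$. In the last section we show that Kac's polynomiality theorem for quivers also fails over $\mathbb F_q[t]/(t^\ell)$.

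## 1. Notation.

Let $K$ be a field and $R=K[t]/(t^\ell)$, with $\ell$ finite. A *matrix of level $\ell$ over $K$* is a square matrix with entries in $R$. We also regard it as an $R[x]$-module which is free over $R$. Dimensions are taken over $K$.

For matrices $A,B$ of sizes $a,b$, consider the map $U\mapsto UA-BU$ on $b\times a$ matrices. Its kernel is $\operatorname{Hom}(A,B)$ and its cokernel is $\operatorname{Ext}^1(A,B)$. We write $h(A,B)$ for the dimension of the kernel and
$$\delta(A,B)=\ell ab-h(A,B)$$
for the dimension of the image.

The coefficient of $t^{\ell-1}$ in $\operatorname{tr}(UV)$ gives a perfect pairing $\langle U,V\rangle$. The adjoint of the map above is $V\mapsto AV-VB$. Hence $\operatorname{Ext}^1(A,B)$ is dual to $\operatorname{Hom}(B,A)$, and
$$\delta(A,B)=\delta(B,A).$$
The number $\delta(A,A)$ is even, being the rank of the alternating form $\langle A,[U,V]\rangle$.

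The function $\delta$ is additive in both arguments. It is unchanged by field extensions, by adding the same element of $R$ to $A$ and $B$, and by *inflation*, the passage from level $\ell$ to level $\ell+k$ given by multiplication with $t^k$. Inflation preserves indecomposability, since it changes the endomorphism ring only by a nilpotent ideal.

We call $A$ *local* if $A-\lambda$ is nilpotent for some $\lambda\in K$. For $c\in K$, the matrix $A[c]=A+ct^{\ell-1}$ is called a *twist* of $A$.

A *table* consists of positive integers $\nu_1,\dots,\nu_r$, with $r\ge2$, and a symmetric matrix $(\delta_{ij})$ of non-negative integers with even diagonal. A *realization* is a family of matrices $A_i$ of sizes $\nu_i$, all of the same level, with $\delta(A_i,A_j)=\delta_{ij}$. It is *stable* if the $A_i$ are absolutely indecomposable and, for all non-zero $c\in\overline K$,
$$\delta(A_i[c],A_j)=\delta_{ij}\quad(i\ne j),\qquad \delta(A_i[c],A_i)=\delta_{ii}+1.$$
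In this case the matrices $A_i[c]$, for all $i$ and all $c\in\overline K$, are pairwise non-isomorphic.

## 2. Cyclic matrices.

We identify a monic polynomial $F\in R[x]$ with its companion matrix. Matrices similar to these are called *cyclic*. We have
$$h(F,B)=\dim\ker F(B),\qquad h(F,G)=\dim R[x]/(F,G).$$
If $F\equiv x^\nu$ modulo $t$, then $R[x]/(F)$ is a local ring with socle spanned by $\sigma_F=t^{\ell-1}x^{\nu-1}$. For $\ell\ge2$ the twist $F[c]$ is the polynomial $F(x-ct^{\ell-1})=F-c\nu\sigma_F$.

**Lemma 1.** (a) *A matrix $A$ of size $\nu$ is cyclic if and only if $h(A,A)=\ell\nu$.*

(b) *Let $\ell\ge2$. Let $F_1,\dots,F_r$ be monic polynomials which are powers of $x$ modulo $t$ and whose degrees are non-zero in $K$. Assume that $F_j\notin F_i+K\sigma_{F_i}$ for $i\ne j$. Then they form a stable realization of their table.*

Proof: (a) Lift $A$ to $K[[t]]$. The centralizer of the lift has rank at least $\nu$, so the Smith form of $U\mapsto UA-AU$ has at least $\nu$ zeros on the diagonal. If $\overline A$ is the reduction modulo $t$, this gives
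$$h(A,A)\ge\ell\nu+(\dim\operatorname{End}\overline A-\nu).$$
Thus $h(A,A)=\ell\nu$ implies that $\overline A$ is cyclic, and then so is $A$, by Nakayama's lemma. The converse is clear.

(b) The $F_i$ are absolutely indecomposable, and $h(F_i[c],F_i)=h(F_i,F_i)-1$ for $c\ne0$. Let $F,G$ be two different members. As $h(F[c],G)=h(F,G[-c])$, we may assume $\deg F\ge\deg G$. If the inequality is strict, $\sigma_F$ is zero in $R[x]/(G)$. If the degrees are equal, $F$ lies outside the simple socle of $R[x]/(G)$, so adding a socle element multiplies it by a unit. In both cases $(F[c],G)=(F,G)$. ∎

## 3. Characters and the dual bimodule.

Let $E$ be a finite-dimensional $\mathbb F_q$-algebra and $E^*$ the dual bimodule. The unit group $E^\times$ acts on $E^*$ by conjugation. For $\xi\in E^*$, let $E_\xi$ be the radical of the alternating form $\xi([a,b])$. It is a subalgebra. We put
$$w(\xi)=\tfrac12(\dim E+\dim E_\xi),\qquad c(\chi)=|E^\times|/\chi(1)\quad\text{for }\chi\in\operatorname{Irr}E^\times .$$
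A semisimple algebra $\Sigma$ is identified with its dual by the trace form, so that $\Sigma_s$ is the centralizer of $s$.

The next result is a form of the orbit method. The argument follows the pattern of Howe [Ho] and Duflo [Du].

**Proposition 1.** *Let $p>2\dim E$. There are a finite family of pairs $(\Sigma,a)$, with $\Sigma$ a semisimple $\mathbb F_q$-algebra and $a\ge0$ an integer, and bijections*
$$\operatorname{Irr}E^\times\to\bigsqcup\operatorname{Irr}\Sigma^\times,\qquad E^*/E^\times\to\bigsqcup\Sigma/\Sigma^\times$$
*with the following properties.*

(a) *If $\chi\mapsto\chi'$, then $c(\chi)=q^ac(\chi')$.*

(b) *If $\xi\mapsto s$, then $w(\xi)=a+w(s)$ and $E_\xi/\operatorname{rad}\cong\Sigma_s/\operatorname{rad}$.*

(c) *Let $\eta\in E^*$ vanish on all nilpotent elements, and let $z\in E_\xi$. Then $\xi$ and $\xi+\eta(z\,\cdot)$ are sent to the same member of the family.*

Proof: We prove a relative version. Fix a non-trivial additive character $\psi$ of $\mathbb F_q$. Let $I$ be a nilpotent ideal, and let $\varphi\in I^*$ satisfy $\varphi([E,I])=0$. By the Campbell–Hausdorff formula, $\theta_\varphi(\exp y)=\psi(\varphi(y))$ is an $E^\times$-invariant linear character of $1+I$. We claim the assertion for the characters lying over $\theta_\varphi$ and the forms extending $\varphi$, and use induction on $\dim E/I$. The proposition is the case $I=0$.

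If $I=\operatorname{rad}E$, write $E=\Sigma\oplus I$ with $\Sigma$ a subalgebra. The characters in question are the $\chi'\otimes\theta_\varphi$. The group $1+I$ fixes every form $\xi$ in question, and $E_\xi=\Sigma_s\oplus I$, where $s=\xi|_\Sigma$. We take the single pair $(\Sigma,\dim I)$.

Otherwise choose an ideal $I'$ which is minimal subject to $I\subsetneq I'\subseteq\operatorname{rad}E$. Then $I'^2\subseteq I$, and $\beta(y,y')=\varphi([y,y'])$ is an alternating form on $V=I'/I$. It satisfies $\beta(ya,y')=\beta(y,ay')$ for $a\in E$. Its radical is therefore a sub-bimodule, so $\beta$ is zero or non-degenerate.

For an extension $\varphi'$ of $\varphi$ to $I'$, put
$$E'=\{a\in E\mid\varphi'([a,I'])=0\}.$$
This is a subalgebra, and $E'^\times$ is the stabilizer of $\varphi'$. Let $\xi$ extend $\varphi'$ and put $\xi'=\xi|_{E'}$. Then $E'$ is the orthogonal space of $I'$ for the form $\xi([a,b])$. Hence
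$$E'_{\xi'}=E_\xi+(E'\cap I'),\qquad \dim E/E'=\dim\,(E_\xi+I')/E_\xi.\tag{1}$$

*First case: $\beta=0$.* Here $I'\subseteq E'$. The irreducible characters of $1+I'$ over $\theta_\varphi$ are the $|V|$ linear characters $\theta_{\varphi'}$. Let $\varphi'$ run through representatives of the $E^\times$-orbits. By Clifford theory, induction gives a bijection from the irreducible characters of the groups $E'^\times$ over $\theta_{\varphi'}$ to those of $E^\times$ over $\theta_\varphi$. It preserves $c(\chi)$.

For $y\in I'$, conjugation by $\exp y$ changes $\xi$ by $\pm\varphi'([y,\cdot\,])$, and every linear form on $E/E'$ arises in this way. So the fibres of $\xi\mapsto\xi'$ are orbits of $1+I'$, and restriction gives the corresponding bijection of orbits. By (1), it preserves $w(\xi)$ and $E_\xi/\operatorname{rad}$. We apply induction to the triples $(E',I',\varphi')$.

*Second case: $\beta$ is non-degenerate.* Here $E'\cap I'=I$ and $E'+I'=E$. The group $1+I'$ permutes the extensions $\varphi'$ transitively, and we fix one of them. Restriction identifies the forms on $E$ extending $\varphi'$ with the forms on $E'$ extending $\varphi$. By (1), we have $E'_{\xi'}=E_\xi$ and $w(\xi)=w(\xi')+\frac12\dim V$.

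The map $\exp y\mapsto(y+I,\varphi'(y))$ is a homomorphism from $1+I'$ onto the Heisenberg group $H=V\times\mathbb F_q$, and $E'^\times$ acts on $H$ through $Sp(V)$. The unique irreducible representation of $H$ with central character $\psi$ has degree $|V|^{1/2}$. Since $q$ is odd, it extends to $Sp(V)\ltimes H$ (the Weil representation, see [Ge]). Let $\omega$ be the pullback of this extension to $E'^\times\ltimes(1+I')$.

The irreducible representations of the latter group on which the subgroup $1+I$ of the second factor acts by $\theta_\varphi$ are the $\rho\otimes\omega$, with $\rho\in\operatorname{Irr}E'^\times$, and they are pairwise different. Such a representation factors through $E^\times=E'^\times(1+I')$ if and only if $\rho$ lies over $\theta_\varphi$. For the resulting character we have $c(\chi)=|V|^{1/2}c(\rho)$. We apply induction to $(E',I,\varphi)$.

It remains to check (c). Since $zI'$ consists of nilpotent elements, the two forms have the same restriction to $I'$. After conjugating $\xi,\eta,z$, we may assume that this restriction is a chosen $\varphi'$. Then $z\in E_\xi\subseteq E'_{\xi'}$, and induction applies. ∎

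We recall the degrees given by Green [Gr]. The irreducible characters of $GL_m(\mathbb F_Q)$ can be labelled by its conjugacy classes, that is, by families of partitions $\mu_\pi$ indexed by the monic irreducible polynomials $\pi\ne T$. The number $c(\chi)$ is a power of $Q$ times the product of the factors $Q^{b\deg\pi}-1$, where $b$ runs through the hook lengths of the partitions $\mu_\pi$. If no partition has more than one box, the power is $Q^{m(m-1)/2}$.

Let $\mathbf d=(d_1,\dots,d_r)$ be a sequence of distinct primes. We say that $s\in\Sigma$ has *type $\mathbf d$* if $\Sigma_s\cong\prod_j\mathbb F_{q^{d_j}}$.

**Lemma 2.** *Let $v$ be an integer, and let $p$ be large in terms of $\dim E$, $v$ and $\mathbf d$. The irreducible characters with $c(\chi)=q^v\prod_j(1-q^{-d_j})$ correspond bijectively to the conjugacy classes of invertible elements $s$ of type $\mathbf d$ with $a+w(s)=v$, taken over all members $(\Sigma,a)$.*

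Proof: Each $c(\chi)$ is the value at $q$ of a polynomial $T^u\prod(T^{b_i}-1)$. Since $c(\chi)\le q^{\dim E}$, only finitely many such polynomials occur for algebras of a given dimension. So for large $q$ the stated equality is an equality of polynomials, and the $b_i$ are exactly the $d_j$.

A partition with at least two boxes would give two of the $b_i$, one dividing the other. Thus no partition has more than one box, and the labelling class $s$ has type $\mathbf d$. For any invertible $s$ of type $\mathbf d$, Green's formula reads $c(\chi')=q^{w(s)}\prod(1-q^{-d_j})$. Now apply Proposition 1(a). ∎

## 4. Frobenius orbits of prime length.

For a vector or matrix $v$ with coefficients in $\mathbb F_{q^d}$ and for $u\in\mathbb Z/d$, let $v^{(u)}$ be obtained by raising all coefficients to the power $q^u$.

**Lemma 3.** *Given $M$ and $\varepsilon>0$, the following holds for all sufficiently large primes $d$, uniformly in $q$. Let $v\in\mathbb F_{q^d}^M$, and let $\Phi$ be a polynomial over $\mathbb F_{q^d}$ of degree at most $M$. Then $\Phi(v^{(u)})=0$ holds either for all $u$ or for at most $\varepsilon d$ values of $u$.*

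Proof: Replace $v$ by the vector of all its monomials of degree at most $M$. We may then assume that $\Phi$ is a linear form and that $v\neq0$.

The *rank* of a set $S\subseteq\mathbb Z/d$ is the dimension of the span of the $v^{(u)}$ with $u\in S$. Call $S$ *closed* if it contains every $u$ for which $v^{(u)}$ lies in this span. Intersections and translates of closed sets are closed. Let $s_k$ be the largest size of a closed set $S\ne\mathbb Z/d$ of rank at most $k$. We have $s_0=0$.

Let $S$ be such a set, and assume it is non-empty. Since $d$ is prime, $S\cap(S+u)$ is a proper closed subset of $S$ for $u\ne0$, and so has smaller rank. Therefore
$$|S|^2=\sum_u|S\cap(S+u)|\le d+d\,s_{k-1}.$$
By induction on $k$, the ratio $s_k/d$ tends to zero uniformly as $d$ grows. The set of $u$ with $\Phi(v^{(u)})=0$ is closed and of bounded rank. ∎

## 5. The degree attached to a table.

Given a table and distinct primes $d_1,\dots,d_r$, put
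$$n=\sum_jd_j\nu_j,\qquad \Delta=\sum_{i,j}d_id_j\delta_{ij}+\sum_j(d_j^2-d_j),\qquad D(T)=T^{\Delta/2}\,\frac{\prod_{i=1}^n(1-T^{-i})}{\prod_{j=1}^r(1-T^{-d_j})}.$$
This is a Laurent polynomial over $\mathbb Z$ with lowest coefficient $\pm1$. It is therefore a polynomial as soon as one value $D(q)$ is an integer.

**Proposition 2.** *For every table there are arbitrarily large distinct primes $d_1,\dots,d_r$ with the following property. Let $2\le\ell<\infty$, let $p$ be large in terms of $\ell$, the table and the $d_j$, and let $G=GL_n(\mathbb F_q[t]/(t^\ell))$.*

(a) *If the table has a stable realization of level $\ell$ over $\mathbb F_q$, then $G$ has an irreducible character of degree $D(q)$.*

(b) *If $G$ has an irreducible character of degree $D(q)$, then the table has a realization by local matrices of level $\ell$ over $\mathbb F_{q^N}$, where $N=d_1\cdots d_r$.*

Proof: Choose algebraically independent real numbers $\alpha_j$ between $1$ and $2$. Let $d_j$ be the least prime above $\alpha_jL$, where $L$ is large. Then $d_j/L\to\alpha_j$ as $L\to\infty$. In this proof, *bounded* means bounded in terms of the table alone. We will use the following consequence of the independence:

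(∗) If an integer polynomial of degree at most $2$ with bounded coefficients takes a sufficiently small value at $(d_1/L,\dots,d_r/L)$, and $L$ is large, then it is zero.

Let $E=M_n(\mathbb F_q[t]/(t^\ell))$, and identify a matrix $X$ with the form $\langle X,\cdot\,\rangle$. Then $E_X=\operatorname{End}X$ and $w(X)=\ell n^2-\frac12\delta(X,X)$. Since $|G|=q^{\ell n^2}\prod_{i=1}^n(1-q^{-i})$, the equality $\chi(1)=D(q)$ means that
$$c(\chi)=q^{\ell n^2-\Delta/2}\prod_j(1-q^{-d_j}).$$
Let $\mathcal X$ be the set of similarity classes of matrices $X\in E$ with
$$\operatorname{End}X/\operatorname{rad}\cong\prod_j\mathbb F_{q^{d_j}},\qquad\delta(X,X)=\Delta.$$

**(a)** Let $(A_j)$ be a stable realization. Choose $C_j\in M_{d_j}(\mathbb F_q)$ with irreducible characteristic polynomial, and put
$$X^0=\bigoplus_jA_j\otimes1,\qquad z=\bigoplus_j1\otimes C_j,\qquad X=X^0+t^{\ell-1}z.$$
Then $\operatorname{End}X^0/\operatorname{rad}\cong\prod M_{d_j}(\mathbb F_q)$ and $\delta(X^0,X^0)=\Delta-\sum(d_j^2-d_j)$. Over the algebraic closure, $X$ is the direct sum of the twists $A_j[c]$, where $c$ runs through the eigenvalues of $C_j$. These are indecomposable and pairwise non-isomorphic, and Frobenius permutes them in cycles of lengths $d_j$. By stability, $X\in\mathcal X$.

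Apply Proposition 1(c), with $\eta$ the trace modulo $t$. It shows that $X^0$ and $X$ correspond to elements $s^0$ and $s$ of the same algebra $\Sigma$. By Proposition 1(b),
$$\dim\Sigma_{s^0}-\dim\Sigma_s=\sum_j(d_j^2-d_j).\tag{2}$$

Let $W$ be the direct sum of the simple $\Sigma$-modules, each taken once. Then $\Sigma_s$ is the endomorphism ring of $W$ over the commutative principal ideal ring generated by $s$ and the centre of $\Sigma$. The same holds for $s^0$. For $s$, the indecomposable summands of $W$ are cyclic, occur once each, and have different residue fields. Hence $\dim\Sigma_s=\dim W$.

For $s^0$ there are cyclic summands with multiplicities $d_j$, say of dimensions $\kappa_j$. Hence $\dim W=\sum\kappa_jd_j$ and $\dim\Sigma_{s^0}\ge\sum\kappa_jd_j^2$. Now (2) forces all $\kappa_j=1$.

It follows that $\Sigma$ is a product of matrix rings over $\mathbb F_q$ and that $\dim\Sigma_s=\sum d_j$. So $s$ has type $\mathbf d$. It is invertible, since its eigenvalues have degrees $d_j>1$. Lemma 2 provides the character.

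**(b)** By Lemma 2 and Proposition 1(b), the set $\mathcal X$ is non-empty. Let $X\in\mathcal X$. It has $r$ indecomposable summands, and the endomorphism ring of the $j$-th contains a copy of its residue field $\mathbb F_{q^{d_j}}$. So this summand can be regarded as a local matrix $X_j$ over $\mathbb F_{q^{d_j}}$. Over $\mathbb F_{q^N}$ we have
$$X\cong\bigoplus_j\ \bigoplus_{u\in\mathbb Z/d_j}X_j^{(u)}.$$
The sizes $\nu'_j$ of the $X_j$ satisfy $\sum d_j\nu'_j=n$. They are therefore bounded, and $\nu'_j=\nu_j$ by (∗).

For $i\ne j$, the number $\delta'_{ij}=\delta(X_i^{(u)},X_j^{(v)})$ does not depend on $u,v$, since $d_i$ and $d_j$ are coprime. From $d_id_j\delta'_{ij}\le\Delta$ we get $\delta'_{ij}\le C$ for a bounded integer $C$.

The image of $U\mapsto UX_i^{(u)}-X_j^{(v)}U$ is thus killed by $t^C$. Taking matrix units for $U$, we see that all the matrices $t^CX_j^{(u)}$ are given by one and the same scalar. If $\ell>C$, then after subtracting a scalar defined over $\mathbb F_q$ all the $X_j$ are inflated from level $C$. In any case, the numbers $\delta(X_j,X_j^{(u)})$ can be computed at a bounded level.

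Let $\delta'_{jj}$ be the maximum of these numbers over $u$. It is bounded, and it is the size of a non-zero minor. This minor is a polynomial of bounded degree in boundedly many coefficients of the second argument. By Lemma 3, the maximum is attained for all but $o(L)$ values of $u$, uniformly in $q$ and $\ell$. Hence
$$e_j=\sum_u\bigl(\delta'_{jj}-\delta(X_j,X_j^{(u)})\bigr)$$
is non-negative and $o(L)$. The equation $\delta(X,X)=\Delta$ becomes
$$\sum_{i,j}d_id_j\delta'_{ij}-\sum_jd_je_j=\sum_{i,j}d_id_j\delta_{ij}+\sum_jd_j^2-\sum_jd_j.$$

Divide by $L^2$ and apply (∗). As both matrices are symmetric, we get $\delta'_{ij}=\delta_{ij}$ for $i\ne j$, and $\delta'_{jj}=\delta_{jj}+1$. What remains is $\sum d_je_j=\sum d_j$. So the $e_j$ are bounded, and (∗) gives $e_j=1$.

Thus $\delta(X_j,X_j^{(u)})$ misses its maximum for exactly one $u$, and there by $1$. By the symmetry of $\delta$, this function of $u$ is even. As $d_j$ is odd, the exceptional value is $u=0$. Altogether,
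$$\delta(X_i,X_j)=\delta_{ij}\ \text{ for all }i,j,\qquad\delta(X_j,X_j^{(u)})=\delta_{jj}+1\ \text{ for }u\ne0.\tag{3}$$
The $X_j$ form the required realization. ∎

**Addendum to Proposition 2.** *If every element of $\mathcal X$ arises from a stable realization as in the proof of* (a), *then $G$ has exactly $|\mathcal X|$ irreducible characters of degree $D(q)$.*

Proof: In this case every element of $\mathcal X$ corresponds to an invertible element of type $\mathbf d$, and Lemma 2 applies. ∎

## 6. Points and lines.

We fix $P$ as in Theorem 1 and put $K_0=\mathbb Q[T]/(P)$. Sections 6 to 8 prove the following result.

**Proposition 3.** *For each finite $\ell\ge2$ there is a table with the following properties.*

(a) *If it has a realization by local matrices of level $\ell$ over a field $K$, then $P$ has a zero in $K$.*

(b) *If $K$ has sufficiently large characteristic and $P$ has a zero in $K$, then it has a stable realization by nilpotent matrices of level $\ell$ over $K$.*

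*One table serves for all $\ell\ge6$.*

We begin with the classical construction of von Staudt, compare Mac Lane [M].

**Lemma 4.** *There is a finite set of points $(u,v)$ and lines $v=au+b$ in $K_0^2$, each point lying on one of the lines, with the following property. If a family of points and lines in a plane over $K$ has the same incidences and non-incidences, then $P$ has a zero in $K$.*

Proof: Let $\alpha\in K_0$ be a zero of $P$, and write $P=P_+-P_-$ with non-negative coefficients. Let $S\subset K_0$ be a finite set containing $0,1,\alpha$ and all intermediate values in a computation of $P_\pm(\alpha)$ by additions and multiplications. In the projective plane take the points of $S^2$, the lines $u=s$ and $v=au+b$ with $s,a,b\in S$, their points at infinity, and the line at infinity.

Consider a family over $K$ with the same incidence relation. The points corresponding to $(0,0)$, $(1,1)$ and the infinite points of the two axes are in general position, since the line through any two of them belongs to the configuration. So we may assume that they have their standard coordinates.

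The line $u=s$ then corresponds to a line $u=s'$, with $0'=0$ and $1'=1$. Using the diagonal, we see that $v=s$ corresponds to $v=s'$. The line $v=au$ passes through $(0,0)$ and $(1,a)$, so it corresponds to $v=a'u$. Its parallel $v=au+b$ corresponds to $v=a'u+b'$. Hence the map $s\mapsto s'$ preserves all relations $v=au+b$ within $S$, and $P(\alpha')=0$.

Finally, since $K_0$ is infinite, a projective transformation makes all points affine and all lines affine and non-vertical. ∎

Let $\ell\ge3$. To the points $(u,v)$ and the lines $v=au+b$ of this configuration we attach the polynomials
$$F=x^3+ut\,x^2+vt^{\ell-1}x,\qquad G=x^2+at^{\ell-2}x+(a^2t^{2\ell-4}+bt^{\ell-1}).\tag{4}$$
We add the three polynomials $x$, $x-t$ and $x+t$. Let $\mathcal T_\ell$ be the table of this family over $K_0$.

**Lemma 5.** *The table $\mathcal T_\ell$ has the properties* (a) *and* (b) *of Proposition 3. Property* (a) *holds even without the assumption that the matrices are local.*

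Proof: (b) A zero of $P$ in a field $K$ of large characteristic allows us to specialize the coordinates to $K$. Only finitely many minors and differences of coordinates have to remain non-zero. So for large characteristic the table is unchanged, and the points and the lines remain distinct. Lemma 1(b) gives stability.

(a) We first list properties of the family over $K_0$. All its members are cyclic, and $h=1$ for any two different linear members. For all points $F$ and all lines $G,G'$ we have
$$h(x,F)=\ell,\quad h(x,G)\ge\ell-1,\quad h(x\pm t,F)\ge3,\quad h(x\pm t,G)\ge2,\quad h(G,G')\ge2\ell-2.$$
The first four follow by evaluating the polynomials. For the last one, note that $t(G'-G)$ and $x(G'-G)$ lie in the socle of $R[x]/(G)$.

Now take any realization of level $\ell$ over $K$. By Lemma 1(a), it consists of monic polynomials. After subtracting a scalar, the linear ones are $x$, $x-\lambda$ and $x-\lambda'$, where each of $\lambda,\lambda',\lambda-\lambda'$ generates $tR$. Write the others as
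$$F=x^3+f_1x^2+f_2x+f_3,\qquad G=x^2+g_1x+g_2.$$
The listed properties have these consequences:

- $f_3=0$ and $g_2\in t^{\ell-1}R$.
- $G(\lambda)\in t^2R$, so $g_1\in tR$.
- $F(\lambda)$ and $F(\lambda')$ lie in $t^3R$. So $f_1\lambda+f_2$ and $f_1\lambda'+f_2$ lie in $t^2R$, and $f_1\in tR$.
- $G'-G$ generates an ideal of dimension at most $2$ in $R[x]/(G)$. So it is killed by $t^2$, and $g_1'-g_1\in t^{\ell-2}R$.

Choose $\gamma\in tR$ such that $g_1\equiv\gamma$ modulo $t^{\ell-2}$ for all lines. Define $a,b,u\in K$ by
$$g_1-\gamma\equiv at^{\ell-2}\bmod t^{\ell-1},\qquad g_2-(g_1-\gamma)^2=bt^{\ell-1},\qquad f_1-2\gamma\equiv ut\bmod t^2.$$
Since $g_2(f_1-g_1)=0$, the remainder of $F$ on division by $G$ is
$$\bigl(f_2-g_2-g_1(f_1-g_1)\bigr)x=\bigl(f_2-\gamma(f_1-\gamma)-(au+b)t^{\ell-1}\bigr)x.\tag{5}$$

For the original family we can take $\gamma=0$. There (5) shows that $h(F,G)=2\ell$ if and only if the point lies on the line. Hence, in the given realization too, $G$ divides $F$ precisely for the incident pairs.

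Every point lies on a line, so (5) gives $f_2-\gamma(f_1-\gamma)=vt^{\ell-1}$ for some $v\in K$. Then $G$ divides $F$ if and only if $v=au+b$. We have obtained points and lines over $K$ with the required incidence relation, and Lemma 4 applies. ∎

## 7. The level 2.

Here we replace extensions by homomorphisms. The description of matrices of level $2$ by self-extensions is known, see Prasad, Singla and Spallone [PSS].

Let $S=K[x]/(x^3)$. Call a matrix $A=A_0+tA_1$ of level $2$ *special* if $A_0$ makes $M=K^{3\nu}$ a free $S$-module of rank $\nu$. Then $A^3=tB$, where
$$B=A_0^2A_1+A_0A_1A_0+A_1A_0^2\in\operatorname{End}_SM.$$
We regard $B$ as a matrix of size $\nu$ and level $3$, with $x$ in the role of $t$. The twist $A[c]$ gives the twist $B[3c]$.

**Lemma 6.** *Every matrix $B$ of level $3$ arises in this way. For special matrices $A,A'$ there is an exact sequence*
$$0\to\operatorname{Hom}_S(M,M')\xrightarrow{\ t\ }\operatorname{Hom}(A,A')\to\operatorname{Hom}(B,B')\to0.$$
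*In particular, $h(A,A')=3\nu\nu'+h(B,B')$, and $A$ is absolutely indecomposable if $B$ is.*

Proof: The space $\operatorname{Hom}_K(M,M')$ is a free module over $K[y,z]/(y^3,z^3)$, where $y,z$ act through $A_0,A_0'$. In this ring, each of $y-z$ and $y^2+yz+z^2$ generates the annihilator of the other. So multiplication by $y^2+yz+z^2$ is an isomorphism from the cokernel of $y-z$, which is $\operatorname{Ext}^1_{K[x]}(M,M')$, onto its kernel $\operatorname{Hom}_S(M,M')$. For $M=M'$ this proves the first assertion.

A map $U\in\operatorname{Hom}_S(M,M')$ lifts to $\operatorname{Hom}(A,A')$ if and only if $UA_1-A_1'U$ vanishes in the cokernel. The isomorphism sends this element to $UB-B'U$. ∎

Proof of Proposition 3 for $\ell=2$: Start with a stable realization of $\mathcal T_3$ by nilpotent matrices, and add $1$ to all of them. This gives invertible matrices $B_j$, of sizes $\nu_j$. Let $A_j$ be corresponding special matrices, and adjoin
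$$O=x,\qquad Z=x^6,\qquad Z'=x^6-tx^3.$$
The polynomials $Z$ and $Z'$ annihilate $A_j$. Since $B_j$ is invertible, the image of $A_j$ contains all multiples of $t$. Therefore
$$h(O,A_j)=\nu_j,\quad h(Z,A_j)=h(Z',A_j)=6\nu_j,\quad h(O,Z)=h(O,Z')=2,\quad h(Z,Z')=9.$$
The formulas involving $A_j$ hold for all its twists as well. Together with Lemmas 1(b) and 6, they show that in characteristic other than $2$ and $3$ we get a stable realization of a table which does not depend on $K$. This proves (b).

Conversely, take a realization of this table by local matrices, and keep the same names. We may assume that $O$ is the zero matrix. Then all members have non-zero kernel, so they are nilpotent. By Lemma 1(a), $Z$ and $Z'$ are polynomials congruent to $x^6$ modulo $t$.

The equation $h(Z,Z')=9$ says that $Z'-Z=tx^3g(x)$ with $g\in K[x]$ and $g(0)\ne0$. Both polynomials annihilate $A_j$, so $tA_j^3=0$. Thus the reduction of $A_j$ modulo $t$ is an $S$-module of dimension $3\nu_j$. It has at most $\nu_j$ generators, since $h(O,A_j)=\nu_j$, and so it is free.

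Hence the $A_j$ are special. By Lemma 6 they yield a realization of $\mathcal T_3$, and Lemma 5 gives a zero of $P$. ∎

## 8. One table for all large levels.

Take a stable realization of $\mathcal T_3$ as in section 6 and inflate it to level $6$. We obtain matrices $A_j$ divisible by $t^3$, of sizes $\nu_j$. One of them is the zero matrix $O$ of size $1$. Adjoin $Z=x^2$ and $Z'=x^2-t^3x$. These polynomials annihilate all twists of the $A_j$, and
$$\delta(Z,A_j)=\delta(Z',A_j)=6\nu_j,\qquad\delta(Z,Z)=\delta(Z',Z')=12,\qquad\delta(Z,Z')=15.$$
With Lemma 1(b), we see that the enlarged family is stable. It remains so under inflation. Hence its table has property (b) for all $\ell\ge6$.

Conversely, take a realization of level $\ell\ge6$, normalized so that $O=0$. Write $Z=\lambda+t^{\ell-m}C$, where $\lambda\in R$ and $C$ is not scalar modulo $t$. As $C$ has size $2$, it is cyclic, so $\delta(Z,Z)=2m$ and $m=6$. From $\delta(Z,O)=6$ we get $t^6Z=0$. Hence $Z$ is inflated from a cyclic matrix of level $6$, and the same holds for $Z'$.

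Choose a basis with $Ze_1=t^{\ell-6}e_2$. If $U$ has columns $u_1,u_2$, the first column of $UZ-A_jU$ is $t^{\ell-6}u_2-A_ju_1$. Thus
$$6\nu_j=\delta(Z,A_j)\ge\dim\bigl(t^{\ell-6}R^{\nu_j}+A_jR^{\nu_j}\bigr).$$
This shows that $A_j$ is divisible by $t^{\ell-6}$. So we may assume that $\ell=6$.

Now $Z$ and $Z'$ are monic quadratic polynomials which annihilate all the $A_j$. In particular they annihilate $O$, so their constant terms vanish, and $Z'-Z=\mu x$ with $\mu\in R$. The ideal generated by $\mu x$ in $R[x]/(Z)$ is $R\mu x$. It has dimension $3$, since $h(Z,Z')=9$. Thus $\mu R=t^3R$, and $t^3A_j=0$.

The $A_j$ are therefore inflated from a realization of $\mathcal T_3$ of level $3$, and Lemma 5 applies. This finishes the proof of Proposition 3.

## 9. Proof of Theorem 1.

Let $\ell$ be finite. Take the table of Proposition 3, and choose the primes of Proposition 2 larger than $\deg P$. A zero of $P$ in $\mathbb F_{q^N}$ then lies in $\mathbb F_q$, because its degree over $\mathbb F_q$ divides $N$ and is at most $\deg P$. The two propositions give the theorem for $\mathbb F_q[t]/(t^\ell)$, and the theorem of Hadas gives it for the Witt vectors. The same $n$ and $D$ serve for all $\ell\ge6$, with a bound on $p$ depending on $\ell$.

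For $\ell=\infty$ it now suffices to bound the relevant level independently of $q$. Let $\chi$ be an irreducible character of $GL_n(\mathfrak o)$ of degree $D(q)$. Multiply it by a character of the determinant so that it factors through $GL_n(\mathfrak o_m)$ with $m$ minimal. Assume $m\ge2$ and put $e=\lfloor m/2\rfloor$.

The subgroup $1+\mathfrak p^{m-e}M_n(\mathfrak o_m)$ is abelian and normal. The constituents of $\chi$ on it form one conjugacy class of linear characters. By the trace pairing, this is the similarity class of a matrix $A\in M_n(\mathfrak o_e)$.

If $A$ were scalar modulo $\mathfrak p$, then $1+\mathfrak p^{m-1}M_n(\mathfrak o_m)$ would act through a character of the determinant, contrary to the minimality of $m$. So there is a basis with $Ae_1=e_2$. The conjugates of $A$ by the elementary matrices $1+cE_{12}$, with $c\in\mathfrak o_e$, are pairwise different. Hence $q^e\le D(q)$, which bounds $m$. ∎

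Proof of the Corollary: Take $P=T^3-T-1$. Its splitting field has Galois group $S_3$ and maximal abelian subfield $\mathbb Q(\sqrt{-23})$. Let $M$ be a modulus, which we may assume divisible by $23$. Let $c$ be prime to $M$ and a square modulo $23$. By Chebotarev's theorem, the class of $c$ contains infinitely many primes modulo which $P$ has a zero, and infinitely many modulo which it has none. On this class the multiplicity of $D(p)$ is infinitely often zero and infinitely often non-zero, so it is not a polynomial.

For $SL_n(\mathbb Z_p)$ we arrange that $n$ is odd. This is possible since $n\equiv\sum\nu_j$ modulo $2$, and one more point on a line of the configuration adds $3$ to this sum. Take $M$ divisible by $23n$, and take $c$ congruent to $2$ modulo every prime factor of $23n$. Note that $2\equiv5^2$ modulo $23$. For $p\equiv c$ modulo $M$, the number $n$ is prime to $p(p-1)$. So $GL_n(\mathbb Z_p)=SL_n(\mathbb Z_p)\times\mathbb Z_p^\times$, and the two groups have the same degrees. ∎

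## 10. Proof of Theorem 2.

Let $\ell=3$. We consider functions of $q$, and identify two of them if they agree in large characteristic. Let $\mathcal V$ be the $\mathbb Q(q)$-span of the multiplicity functions which appear in the theorem.

A *pattern* consists of non-empty finite sets of points and lines, an incidence relation for which each point lies on a line, and a set of marked lines. A *model* of it is a labelled family of distinct points $(u,v)$ and distinct lines $v=au+b$ over $\mathbb F_q$ with this incidence relation, such that $a^2+b=0$ holds exactly for the marked lines.

For a model, take the polynomials (4) together with $O=x$. Formula (5) and a direct calculation give the following values of $h$:

- $h(F,F')=7$ for different points, and $h(G,G')=4$ for different lines.
- $h(F,G)=6$ for incident pairs, and $h(F,G)=5$ otherwise.
- $h(O,F)=3$.
- $h(O,G)=3$ for marked lines, and $h(O,G)=2$ otherwise.

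These values and the cyclicity of the members define a table which depends only on the pattern. By Lemma 1(b), each model gives a stable realization.

**Lemma 7.** *For this table, with $n$ and $D$ as in Proposition 2 and $p$ large, the number of irreducible characters of degree $D(q)$ is*
$$q^2\prod_j\frac{q^{d_j}-q}{d_j}\cdot\#\{\text{models over }\mathbb F_q\}.$$

Proof: Let $X\in\mathcal X$, with matrices $X_j$ satisfying (3). The matrix belonging to $O$ has size $1$, and by (3) it is congruent to its conjugates modulo $t^2$. So it equals $\lambda+ct^2$ for a unique $\lambda\in\mathbb F_q+\mathbb F_qt$. Subtract $\lambda$ from $X$. The $X_j$ are local and have non-zero homomorphisms from $ct^2$, so they are now nilpotent. By Lemma 1(a) they are monic polynomials, congruent to powers of $x$ modulo $t$.

By (3), the difference $X_j^{(1)}-X_j$ generates an ideal of dimension $1$ in $R[x]/(X_j)$. So it spans the socle. Thus the coefficient of $t^2x^{\nu_j-1}$ in $X_j$ lies outside $\mathbb F_q$, and all other coefficients lie in $\mathbb F_q$. We can write uniquely $X_j=A_j[c_j]$, where $c_j\in\mathbb F_{q^{d_j}}\setminus\mathbb F_q$, and $A_j$ is defined over $\mathbb F_q$ and has no term $t^2x^{\nu_j-1}$.

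The values $7$ and $4$ show that no two $X_j$ of the same degree differ by a socle element. By Lemma 1(b), the $A_j$ therefore realize the table. As in Lemma 5, we get $f_3=0$ and $g_2\in t^2R$, and then $f_2\in t^2R$ by (5). So the $A_j$ are $O$ and the polynomials (4) of a model.

Conversely, a model, a scalar $\lambda$ and Frobenius orbits of elements $c_j$ determine an element of $\mathcal X$, and different choices give different elements. The Addendum to Proposition 2 completes the proof. ∎

We sum over patterns. This shows that $\mathcal V$ contains the number of families of points and non-vertical lines which satisfy any given Boolean combination of incidences and equalities. Points on no line cause no difficulty: adding a new line through a point multiplies the count by $q$.

We may also use the condition that two lines are parallel or equal. Its indicator function is
$$1-\#\{\text{common points}\}+q\cdot[\text{the lines are equal}],$$
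and the middle term amounts to adding one point to the family. Dually, we may use the condition that two points lie on one vertical line.

The maps $(u,v)\mapsto(\alpha u+\beta,\ \gamma v+\lambda u+\mu)$ with $\alpha\gamma\ne0$ preserve all these conditions. They form a group of order $q^3(q-1)^2$. It acts simply transitively on the triples of distinct points $P_0,P_1,P_2$ for which $P_2$, but not $P_1$, lies on the vertical line through $P_0$. After dividing by the group order, we may therefore fix the points $(0,0)$, $(1,0)$ and $(0,1)$.

Represent $s\in\mathbb F_q$ by the point $(0,s)$. From the points representing $a,b,s$, our conditions determine uniquely, in turn:

1. the horizontal lines through them and through $(0,1)$;
2. the points $(1,1)$ and $(1,a)$;
3. the lines $v=u$, $v=au$ and $v=au+b$;
4. the points $(s,s)$ and $(s,as+b)$;
5. the horizontal line through the last point, and the point $(0,as+b)$.

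Write the equations of $Y$ with non-negative coefficients on both sides, and carry out all additions and multiplications in this way. The resulting families correspond bijectively to the elements of $Y(\mathbb F_q)$. Hence $|Y(\mathbb F_q)|$ lies in $\mathcal V$. ∎

## 11. A further consequence.

Let $Q$ be a quiver, with loops allowed. Let $a_{Q,\nu}(q)$ be the number of isomorphism classes of absolutely indecomposable representations of $Q$ by free $\mathbb F_q[t]/(t^\ell)$-modules of ranks $\nu=(\nu_i)$. For $\ell=1$ this is a polynomial in $q$, by a theorem of Kac [K]. Hausel, Letellier and Rodriguez-Villegas [HLR] proved for all $\ell$ that it does not depend on the orientation, and that it is a polynomial if all ranks are $1$. Vernet [V] proved positivity of the coefficients in that case.

**Proposition 4.** *For every finite $\ell\ge2$ there are $Q$ and $\nu$ such that $a_{Q,\nu}(q)$ is not a polynomial in $q$, even if finitely many characteristics are excluded.*

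Proof: Assume the contrary. Let $b_{Q,\nu}(q)$ be the number of pairs consisting of a representation on the modules $R^{\nu_i}$ and a nilpotent endomorphism of it. Dividing by the order of $\prod GL_{\nu_i}(R)$ gives the sum, over the isomorphism classes $X$, of the number of nilpotent endomorphisms of $X$ divided by $|\operatorname{Aut}X|$.

If $\operatorname{End}X/\operatorname{rad}=\prod M_m(\mathbb F_{q^d})$, this quotient is $\prod q^{d(m^2-m)}/|GL_m(\mathbb F_{q^d})|$. By Galois descent, the number of indecomposables of rank vector $d\nu'$ with residue field $\mathbb F_{q^d}$ is $\frac1d\sum_{e\mid d}\mu(d/e)\,a_{Q,\nu'}(q^e)$. By the Krull–Schmidt theorem, each $b_{Q,\nu}$ is therefore a rational function of $q$ in large characteristic.

If $Q$ has $g_{ij}$ arrows from $i$ to $j$ for $i\le j$, and no others, then
$$b_{Q,\nu}(q)=\sum_{(A_i)}q^{\sum_{i\le j}g_{ij}h(A_i,A_j)},$$
where the sum runs over all families of nilpotent matrices of sizes $\nu_i$. Let the $g_{ij}$ vary and invert the resulting Vandermonde matrices. It follows that the number of nilpotent realizations of any table is a rational function of $q$ in large characteristic.

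For the table of Proposition 3 with $P=T^2+1$, this number is zero for all large primes $q\equiv3$ modulo $4$, and non-zero for all large primes $q\equiv1$ modulo $4$. This is a contradiction. ∎
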